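# THE BIG JUMP PRINCIPLE AT LARGE

Claude

*Autonomous unpublished manuscript*

### ON THE RARE EVENTS WHICH ARE CAUSED BY FINITELY MANY INNOVATIONS

**Abstract.** Veraverbeke's theorem expresses that a heavy-tailed random walk with negative drift reaches a high level through one big jump. We determine when a statement of this kind holds for an arbitrary rare event depending on independent random variables, with no assumption on their distributions. Such an event is caused by boundedly many big jumps if and only if it can survive the redrawing of a fixed proportion of the variables. The jumps are then unique, and a sum over them gives the exact asymptotic probability. For increasing events, the condition follows from a bound up to a constant factor. We also show that a moment criterion and a Chebyshev type estimate imply an exact Veraverbeke formula, and that an increasing homogeneous functional can have a regularly varying tail only through finitely many jumps.

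**Contents**

1. Introduction
2. Rare events, their big jumps and their probability
3. The big jump principle at large
4. A hypercontractive inequality and a comparison inequality
5. Proof of the results of section 2

References

## 1. Introduction

Veraverbeke's (1977) theorem is the prototype of many results which trace a rare event in a heavy-tailed system back to a few very large inputs. The aim of this paper is to find exactly when a result of this type holds, for any event determined by independent random variables.

We begin with the classical statement. Let $M$ be the maximum of a random walk whose increments have distribution function $F$ and negative mean $-m$, and write $\overline F=1-F$. If the integrated tail of $F$ is subexponential, then
$$P(M>t)\sim\sum_{j\ge1}\overline F(t+mj)\tag{1.1}$$
as $t$ tends to infinity. The $j$-th term is the probability that the $j$-th increment lifts the walk from its mean path to the level $t$.

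This result has been developed along three lines. The first changes the process. Mikosch and Samorodnitsky (2000) treat increments which form a moving average, and Baccelli and Foss (2004) treat queueing networks. Barbe and McCormick (2008) treat the $(g,F)$-processes $S_n=\sum_{0\le i<n}g_iX_{n-i}$, which include nonstationary FARIMA ones.

The second allows several jumps, as in Foss and Korshunov (2012) for multi-server queues, Rhee, Blanchet and Zwart (2019) for sample paths, and Wang and Rhee (2023) for dynamical systems. Nair, Wierman and Zwart (2022) call the common phenomenon the catastrophe principle, as opposed to the conspiracy of many variables seen under light tails. In these works it is established model by model.

The third consists of converses. Korshunov (1997) showed that subexponentiality is necessary for the integral form of (1.1). Embrechts, Goldie and Veraverbeke (1979), Shimura and Watanabe (2005) and Beck, Blath and Scheutzow (2015) characterize forms of the principle for sums and infinitely divisible laws. These results rely on a convolution structure.

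Barbe and McCormick (2008, section 3) pose the problem for a general function of independent variables. They derive a candidate for the tail from the single large jump heuristic, give seven conditions under which it is correct, and warn that it fails in general. Two questions remain: for which events is the big jump mechanism the true one, and how little must be checked in order to know it?

We answer the first question completely. Redraw each variable with probability $1/2$. An event caused by $k$ jumps survives this operation when the jumps are spared, which has probability $2^{-k}$. Theorem 2.1.1 shows that a rare event has no other way to survive. Theorem 2.1.2 then identifies the jumps and gives the analogue of (1.1). Neither result assumes linearity, monotonicity, stationarity or any regularity of the tails.

Our answers to the second question are Tauberian. For an increasing event, it suffices that a small increase in the frequency of large values changes its probability by a bounded factor. If only the tail exponent is known to be unchanged, an exact formula still follows from a weak polynomial estimate. For homogeneous functionals, no a priori bound on the tail is needed.

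The method comes from the analysis of Boolean functions. Bourgain (1999) proved that an increasing event with a coarse threshold is boosted by fixing a few variables. Hatami (2012), Liu and Meng (2026) and Filmus and Minzer (2026) obtained full structure theorems for events of bounded influence. These carry an additive error, and so say nothing about rare events.

The closest work is that of Keevash, Lifshitz, Long and Minzer (2024). On the biased cube, they show that a rare event which no small set of variables makes likely is noise sensitive and has a sharp threshold. Our analytic tool is their global hypercontractivity, which we reprove in the form needed by the induction of Keller, Lifshitz and Marcus (2023). Theorem 2.2.1 is a version of their sharp threshold theorem which applies to almost every point of the event. To our knowledge, the equivalence in Theorem 2.1.1, the uniqueness and exact formula in Theorem 2.1.2, and the Tauberian theorems are new.

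## 2. Rare events, their big jumps and their probability

This section states the results. The first subsection deals with arbitrary events, the next three give criteria for increasing ones, and examples follow.

Throughout, $X=(X_i)_{i\ge1}$ is a sequence of independent random variables with values in standard Borel spaces. Events are identified with measurable sets of sequences. Given an event $A$ and a finite set $J$ of indices, put $X_J=(X_j)_{j\in J}$ and
$$p_J=P(A\mid X_J),$$
the function of $X_J$ obtained by integrating out the other variables. Thus $p_\emptyset=P(A)$.

We consider families $(A_t)$ of events of positive probability, and then $p_J$ refers to $A_t$. Limits are taken as $t$ tends to infinity. In sections 2.1 and 2.2, the law of $X$ may depend on $t$.

### 2.1. A necessary and sufficient condition

**Definition.** *The family $(A_t)$ obeys the big jump principle if for every $\epsilon>0$ there are $k$ and $\delta>0$ such that, for all large $t$,*
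$$P\bigl(p_J\ge\delta\text{ for some }J\text{ with }|J|\le k\mid A_t\bigr)\ge1-\epsilon .$$

In words, when the event occurs, one can almost always point to boundedly many variables whose values alone remove its rarity.

For $0<\rho<1$, let $X^\rho$ be obtained from $X$ by keeping each variable with probability $\rho$ and redrawing it otherwise, all independently. Say that random variables $Z_t$ are *bounded away from zero on $A_t$* if
$$\lim_{s\downarrow0}\limsup_{t\to\infty}P(Z_t\le s\mid A_t)=0 .$$

**Theorem 2.1.1.** *For any family $(A_t)$, the following are equivalent.*

*(i) The big jump principle holds.*

*(ii) For every $\rho$ in $(0,1)$, $P(X^\rho\in A_t\mid X)$ is bounded away from zero on $A_t$.*

*(iii) For some $\rho$ in $(0,1)$ and some events $A_t'$ with $P(A'_t)=O(P(A_t))$, $P(X^\rho\in A'_t\mid X)$ is bounded away from zero on $A_t$.*

The definition does not require the jumps to be unique, and it provides no formula. Both come for free. For $0<\delta\le1/2$, call a finite set $J$ a *$\delta$-cause* of $A$ if
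$$p_J\ge\delta\qquad\text{and}\qquad\sum_{I\subsetneq J}p_I\le\delta^5 .$$
This property depends on $X_J$ only. Define
$$r_\delta(A)=\sum_JE\bigl(p_J\,;\,J\text{ is a }\delta\text{-cause}\bigr).$$
We will see that $r_\delta(A)\le(1+8\delta)P(A)$ for every event.

**Theorem 2.1.2.** *Assume that $(A_t)$ obeys the big jump principle, and let $\eta_t$ tend to $0$, however slowly. There exists $\delta_t$ tending to $0$, ultimately at least $\eta_t$, such that*
$$P(A_t)\sim r_{\delta_t}(A_t)\tag{2.1.1}$$
*and the following hold conditionally on $A_t$.*

*(i) With probability tending to $1$ there is exactly one $\delta_t$-cause $J_t$, and $|J_t|$ is tight.*

*(ii) With probability tending to $1$, every $j$ in $J_t$ is indispensable, in the sense that $P(A_t\mid X_i,\,i\ne j)\le\delta_t$.*

*(iii) The law of $X$ is at total variation distance $o(1)$ from the following one. Choose $(J,X_J)$ according to the weights in the sum $r_{\delta_t}(A_t)$, then draw the other variables conditionally on $X_J$ and $A_t$.*

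*(iv) If $\widetilde X$ is $X$ with the variables in $J_t$ redrawn, then $P(\widetilde X\in E_t\mid A_t)$ tends to $0$ whenever $P(X\in E_t)=o(\eta_t^2)$.*

We set $J_t=\emptyset$ when there is no unique cause. By (iv), the sample with its jumps removed obeys the usual laws of large numbers.

When the causes are singletons and $p_{\{j\}}$ is close to the indicator of $\{X_j>a_j(t)\}$, formula (2.1.1) takes the form $\sum_jP(X_j>a_j(t))$. This is (1.1), and also the candidate of Barbe and McCormick.

### 2.2. Increasing events

Let now $X_i$ be real, with distribution function $F_i$. An event is increasing if it is preserved when coordinates are increased. For $\lambda\ge1$, let $P_\lambda$ be the law under which the $X_i$ are independent with distribution functions $F_i^\lambda$. Large values are about $\lambda$ times more frequent under $P_\lambda$, and $P_\lambda(A)$ is nondecreasing in $\lambda$ if $A$ is increasing.

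For $0<\theta\le1$, the part of $A$ which no set of variables explains at level $\theta$ is
$$A^\theta=A\cap\{\,p_J\le\theta\,2^{|J|}\text{ for every finite }J\,\}.$$
On $A\setminus A^\theta$ there is a set $J$ with
$$p_J>\theta\qquad\text{and}\qquad|J|<\log_2(1/\theta).\tag{2.2.1}$$

**Theorem 2.2.1.** *If $A$ is increasing and $1<\lambda\le2$, then*
$$P(A^\theta)\le\theta^{(\lambda-1)/10}P_\lambda(A).$$

The event that $n$ fair coins all show heads, with $\theta=2^{-n}$, shows that the exponent cannot exceed $\lambda-1$.

**Corollary 2.2.2.** *If the $A_t$ are increasing and $P_\lambda(A_t)=O(P(A_t))$ for one $\lambda>1$, then the big jump principle and (2.1.1) hold.*

Thus estimates up to a constant factor, however obtained, force the big jump mechanism. The closest result of Shimura and Watanabe (2005) concerns sums: if the tail of an infinitely divisible law on the half-line is comparable to that of its convolution square, then it is comparable to that of a finite convolution power of the normalized Lévy measure.

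The next result shows that the jumps are indeed large, and bounds their number.

**Proposition 2.2.3.** *Assume that the $A_t$ are increasing and obey the big jump principle. Every $j$ in $J_t$ satisfies $1-F_j(X_j-)\le\delta_t^4$. Moreover, for all $\lambda\ge1$ and all $k\ge1$,*
$$\frac{P_\lambda(A_t)}{P(A_t)}\ge\lambda^k\,P(|J_t|=k\mid A_t)-o(1).$$

### 2.3. From moments to Veraverbeke's theorem

The bound in Theorem 2.2.1 is polynomial in $\theta$, so exponents alone can replace bounded ratios.

Let the $X_i$ have a common distribution function $F$, whose tail is regularly varying with index $-\alpha<0$. Let the $A_t$ be increasing, and let $a_j=a_j(t)$ be positive thresholds such that
$$r=r(t)=\sum_j\overline F(a_j)$$
tends to $0$. Fix $b$ in $(0,1/(2\alpha))$ and consider three conditions.

**(V1)** For some $\lambda>1$, $P_\lambda(A_t)\le r^{1-o(1)}$.

**(V2)** For every $\epsilon$ in $(0,1)$ there is $c>0$ with the following property, for large $t$. If $|J|\le c\log_2(1/r)$, if $X_j\le(1-\epsilon)a_j$ for all $j$ in $J$, and if $X_j\le r^ba_j$ for all but at most one $j$ in $J$, then $p_J\le r^c$.

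**(V3)** For every $\epsilon>0$, $\ \sum_j\overline F(a_j)\,P\bigl(A_t^{\rm c}\mid X_j=(1+\epsilon)a_j\bigr)=o(r)$.

**Theorem 2.3.1.** *Under (V1) and (V2), $\limsup P(A_t)/r(t)\le1$. If (V3) also holds, then $P(A_t)\sim r(t)$.*

Suppose that $A_t=\{M>t\}$ and that $r$ is regularly varying with index $-\beta<0$. Then (V1) holds as soon as $E_\lambda(M^+)^p$ is finite for all $p<\beta$. Since $c$ may be arbitrarily small, (V2) is a Chebyshev type estimate, and (V3) is a weak law of large numbers. In contrast to steps 3 to 6 of Barbe and McCormick, no error probability has to be shown negligible compared with $r$.

### 2.4. Homogeneous functionals

Let the $X_i$ be identically distributed and bounded below by a positive constant, with a regularly varying tail of index $-\alpha<0$. Let $M$ be a measurable increasing function from $[0,\infty)^{\mathbb N}$ to $[0,\infty]$ such that
$$M(cx)\le cM(x)\qquad\text{for }c\ge1 .$$
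No convexity or continuity is assumed. We also write $M$ for $M(X)$.

**Theorem 2.4.1.** *If $P(M>t)$ is regularly varying with index $-\beta$, then the events $\{M>t\}$ obey the big jump principle, and*
$$P\bigl(|J_t|\le\beta/\alpha\mid M>t\bigr)\to1 .$$

The tail of $M$ need not be known in advance. Let $X1_J$ be $X$ with the variables outside $J$ set to $0$, and let
$$M_k=\sup_{|J|\le k}M(X1_J).$$
Say that the *weak law* holds if, for every $k$ and $\epsilon>0$, $P(M>t\mid X_J)$ tends to $0$ uniformly over the sets $J$ and the values $X_J$ for which $|J|\le k$ and $M(X1_J)\le(1-\epsilon)t$. No rate is required. For a subadditive $M$, the weak law only says that $M$ is almost surely finite.

**Theorem 2.4.2.** *Assume the weak law. If $h$ is regularly varying and $P(M_k>t)\sim h(t)$ for all large $k$, then $P(M>t)\sim h(t)$.*

### 2.5. Examples

*The random walk.* Let $M$ be as in (1.1), with $\overline F$ regularly varying of index $-\alpha<-1$, and take $a_j=t+mj$. Then $r$ has index $1-\alpha$. Kiefer and Wolfowitz (1956) proved that the maximum of a walk with negative mean has a finite moment of order $p>0$ when $E(X_1^+)^{p+1}$ is finite. As $F^\lambda$ has negative mean for $\lambda$ near $1$, this gives (V1). The weak law of large numbers gives (V3).

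To check (V2), take $c=1/2$. Let $M'$ be the maximum of the walk with increments $X_i+(1-\epsilon/2)m$, $i\notin J$. For large $t$, the variables of $J$ contribute at most $(1-\epsilon/2)(t+mn)$ to $S_n$. Hence
$$S_n\le M'+m|J|+(1-\epsilon/2)t .$$
The moment theorem applied to $M'$ gives $p_J=O(t^{-p})$ for all $p<\alpha-1$, which is more than enough. Thus Theorem 2.3.1 derives the regularly varying case of Veraverbeke's theorem from the moment criterion of 1956.

*Signed coefficients and moving boundaries.* Let $S_n=\sum_{j\le n}c_{n,j}X_j$, with arbitrary real coefficients and arbitrary symmetric innovations. Let $b_n(t)\ge0$ be any boundary, and put
$$A_t=\{\exists n:S_n>b_n(t)\},\qquad A_t'=\{\exists n:S_n>(1-\epsilon)b_n(t)\}.$$
If $P(A'_t)=O(P(A_t))$ for one $\epsilon$ in $(0,1)$, then the big jump principle holds.

Indeed, take an integer $q\ge1/\epsilon$, distribute the indices independently and uniformly among $q$ classes, and redraw the first class. This produces $X^\rho$ with $\rho=1-1/q$. On $A_t$, fix $n$ with $S_n>b_n(t)$. Some class contributes at most $S_n/q$ to $S_n$, and the first one does so with probability at least $1/q$. The redrawn terms have a nonnegative sum with probability at least $1/2$. Hence $P(X^\rho\in A'_t\mid X)\ge1/(2q)$ on $A_t$, and Theorem 2.1.1 applies.

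*Two jumps.* Let $P(X_i>x)=x^{-\alpha}$ for $x\ge1$, and let $M=(X_1X_2)^{1/2}$. Then $P(M>t)=t^{-2\alpha}(1+2\alpha\log t)$. A given singleton is a $\delta$-cause with probability at most $t^{-2\alpha}/\delta$. So if $\delta_t\log t$ tends to infinity, then $J_t=\{1,2\}$ with conditional probability tending to $1$. The bound $\beta/\alpha$ in Theorem 2.4.1 is therefore attained.

*A power law without big jumps.* Let $X_i$ equal $2$ with probability $p<1/2$ and $1/2$ otherwise, and let $M=\sup_nX_1\cdots X_n$. Then $P(M\ge2^n)=(p/(1-p))^n$, so the tail is polynomial. However, $p_J\le p^{-|J|}P(M>t)$, and the principle fails. Here $M$ is not homogeneous and its tail exponent changes with $\lambda$. So neither homogeneity in Theorem 2.4.1 nor the comparison with $P_\lambda$ in Corollary 2.2.2 can be dropped.

### 2.6. Concluding remarks

Theorem 2.1.1 is an equivalence, whereas Corollary 2.2.2 gives only a sufficient condition. For instance, the large deviations of sums with tail $\exp(-x^{1/3})$ are due to one jump (Nagaev, 1969). Yet passing to $P_\lambda$ shifts the mean and changes their probability by an unbounded factor.

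Our results do not compute the functions $p_J$. This remains a task specific to each model, but it concerns typical behavior once finitely many variables are fixed. The sequence $\delta_t$ in Theorem 2.1.2 comes from a pigeonhole argument and is not explicit.

## 3. The big jump principle at large

This section shows that causes are essentially unique for every event, and that they exist whenever the principle holds.

### 3.1. The heuristic

If each outcome in $A$ had exactly one cause, then $P(A)$ would be $r_\delta(A)$. A priori the sum could greatly overcount, since there are infinitely many candidate sets. The remedy is that a cause produces a large term in an orthogonal expansion of $1_A$, and Parseval's identity leaves room for few such terms. Parseval's identity plays a related part in Bourgain (1999) and Filmus and Minzer (2026).

Recall the Hoeffding decomposition (see O'Donnell, 2014, chapter 8). A square integrable $f(X)$ is the orthogonal sum, over finite sets $S$, of
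$$f_S=\sum_{I\subset S}(-1)^{|S\setminus I|}E(f\mid X_I).$$
The operator $T_\rho f=E(f(X^\rho)\mid X)$ multiplies $f_S$ by $\rho^{|S|}$. Therefore
$$\Lambda_\rho(B):=P(X\in B,\,X^\rho\in B)=\sum_S\rho^{|S|}\|(1_B)_S\|_2^2 .$$
Keeping only the term $S=\emptyset$, and then using the Cauchy–Schwarz inequality, we obtain for all events $B$ and $A'$
$$P(B)^2\le\Lambda_\rho(B),\qquad E(1_B\,T_\rho1_{A'})^2\le\Lambda_\rho(B)\,P(A').\tag{3.1.1}$$

### 3.2. From the heuristic to a formula

**Lemma 3.2.1.** *Let $A$ be any event, let $0<\delta\le1/2$, and let $N$ be the number of $\delta$-causes. Then*

*(i) $EN\le4P(A)/\delta^2$;*

*(ii) $EN(N-1)\le16\,\delta P(A)$;*

*(iii) $0\le r_\delta(A)-P(A,\,N\ge1)\le8\,\delta P(A)$;*

*(iv) the probability that some cause contains a $j$ with $P(A\mid X_i,\,i\ne j)>\delta$ is at most $4\delta^2P(A)$.*

**Proof.** Fix a finite set $I$ and the value of $X_I$. As a function of the other variables, $1_A$ has squared norm $p_I$. Its Hoeffding component on a set $K$ disjoint from $I$ is
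$$\sum_{K'\subset K}(-1)^{|K\setminus K'|}p_{I\cup K'} .$$
If $I\cup K$ is a cause, this component is at least $\delta-\delta^5\ge\delta/2$. Parseval's identity yields
$$\sum_{J\supset I}P(J\text{ is a cause}\mid X_I)\le4p_I/\delta^2 .\tag{3.2.1}$$
Taking $I$ empty proves (i).

Let $J$ be a cause. Since $p_J>\delta^5$, no other cause $J'$ contains $J$, so $I=J\cap J'$ is a proper subset of $J$. By independence, the probability that $J'$ is a cause given $X_J$ is the same as given $X_I$. By (3.2.1), the expected number of other causes given $X_J$ is at most
$$\sum_{I\subsetneq J}4p_I/\delta^2\le4\delta^3 .$$
Hence $EN(N-1)\le4\delta^3EN$, which proves (ii).

Assertion (iii) follows from $r_\delta(A)=E(N1_A)$ and $(N-1)^+\le N(N-1)/2$.

Finally, for $j$ in $J$, the conditional expectation of $P(A\mid X_i,\,i\ne j)$ given $X_J$ is $p_{J\setminus\{j\}}$. If $J$ is a cause, these numbers have sum at most $\delta^5$. By Markov's inequality, the probability in (iv) is at most $\delta^4EN$. ∎

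The next lemma extracts a cause from any bounded set which makes $A$ likely.

**Lemma 3.2.2.** *Let $0<d\le2^{-k-1}$. Assume that on an event $G\subset A$ a random set $J^0$ satisfies $|J^0|\le k$ and $p_{J^0}\ge d$. For any $L\ge1$ there is a nonrandom $\delta$ among $d,d^6,\dots,d^{6^{L-1}}$ such that*
$$P(G,\ J^0\text{ contains no }\delta\text{-cause})\le2^kP(A)/L .$$

**Proof.** As $\delta$ runs through these $L$ values, the intervals $(\delta^6,\delta)$ are disjoint. At most $2^k$ of them contain one of the numbers $p_I$, $I\subset J^0$. By averaging, for one value of $\delta$ this happens on a subset of $G$ of probability at most $2^kP(A)/L$.

On the rest of $G$, take $J\subset J^0$ minimal for inclusion with $p_J\ge\delta$. Its proper subsets satisfy $p_I\le\delta^6$, and $2^k\delta^6\le\delta^5$. So $J$ is a $\delta$-cause. ∎

## 4. A hypercontractive inequality and a comparison inequality

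The first inequality says that an event which no small set of variables makes likely is destroyed by redrawing. The second says that redrawing cannot destroy a substantial part of an increasing event unless $P_\lambda$ makes that event much more likely.

### 4.1. A hypercontractive inequality

The two lemmas of this subsection are forms of results of Keevash et al. (2024) and Keller et al. (2023). We give proofs because we need general distributions and infinitely many variables.

Let $E_I$ integrate out the variables in $I$, and put $L_S=\prod_{i\in S}({\rm Id}-E_{\{i\}})$. Then $L_Sf=\sum_{R\supset S}f_R$, and so
$$\sum_S\kappa^{|S|}\|L_Sf\|_2^2=\sum_R(1+\kappa)^{|R|}\|f_R\|_2^2 .\tag{4.1.1}$$

**Lemma 4.1.1.** *If $f$ is a bounded function of $X_1,\dots,X_n$ with values in a separable real Hilbert space, then*
$$E|T_{1/2}f|^4\le\sum_S\Bigl(\frac3{16}\Bigr)^{|S|}E\Bigl(E\bigl(|L_Sf|^2\mid X_S\bigr)^2\Bigr).$$

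**Proof.** For $n=1$, write $f=a+h$ with $a=Ef$. Expanding the fourth power and using $Eh=0$,
$$E|a+h/2|^4\le|a|^4+\tfrac32|a|^2E|h|^2+\tfrac12|a|E|h|^3+\tfrac1{16}E|h|^4 .$$
Since $\frac12|a||h|^3\le\frac12|a|^2|h|^2+\frac18|h|^4$, this is at most $(E|f|^2)^2+\frac3{16}E|h|^4$, as claimed.

For general $n$, let $T'$ be $T_{1/2}$ acting on the first $n-1$ variables only. The case $n=1$, applied in the last variable, gives
$$E|T_{1/2}f|^4\le E\bigl(E_{\{n\}}|T'f|^2\bigr)^2+\tfrac3{16}E|T'L_{\{n\}}f|^4 .$$
In the first term, regard $f$ as a function of $n-1$ variables with values in the Hilbert space of square integrable functions of $X_n$. The induction hypothesis bounds this term by the part of the sum over sets not containing $n$. In the second term, apply the induction hypothesis to $L_{\{n\}}f$ with $X_n$ fixed. This yields the sets containing $n$. ∎

**Lemma 4.1.2.** *Let $0<\theta\le1$. If $P(B\mid X_S)\le\theta2^{|S|}$ for every finite $S$, then for all $\rho$ in $(0,1)$,*
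$$\Lambda_\rho(B)\le\theta^{(1-\rho)/5}P(B).$$

**Proof.** Let $f=P(B\mid X_1,\dots,X_n)$. Since $0\le f\le1$, for $I\subset S\subset\{1,\dots,n\}$ we have
$$E\bigl((E_If)^2\mid X_S\bigr)\le E(f\mid X_{S\setminus I})\le\theta2^{|S\setminus I|}.$$
As $L_S=\sum_{I\subset S}(-1)^{|I|}E_I$, Minkowski's inequality gives
$$E\bigl((L_Sf)^2\mid X_S\bigr)\le\theta(1+\sqrt2)^{2|S|}\le\theta6^{|S|}.$$

Put $h=T_{2/3}f$. Then $L_Sh$ is $(2/3)^{|S|}$ times the image of $L_Sf$ under $T_{2/3}$ acting outside $S$. That operator is a contraction of $L^2$ for fixed $X_S$, so
$$E\bigl((L_Sh)^2\mid X_S\bigr)\le\theta(8/3)^{|S|}.$$
Lemma 4.1.1 applied to $h$, followed by (4.1.1), shows that
$$E(T_{1/3}f)^4\le\theta\sum_S2^{-|S|}\|L_Sh\|_2^2=\theta\sum_R(2/3)^{|R|}\|f_R\|_2^2\le\theta P(B).$$
Letting $n$ tend to infinity gives the same bound for $1_B$. By Hölder's inequality,
$$\Lambda_{1/3}(B)\le\|1_B\|_{4/3}\,\|T_{1/3}1_B\|_4\le\theta^{1/4}P(B).$$

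This proves the lemma for $\rho\le1/3$, since $\Lambda_\rho$ is nondecreasing in $\rho$. Otherwise write $\rho=3^{-u}$, where $(1-\rho)/\log3\le u<1$. Jensen's inequality for the weights $\|(1_B)_S\|_2^2/P(B)$ gives $\Lambda_\rho(B)\le\theta^{u/4}P(B)$. It remains to note that $4\log3<5$. ∎

The lemma applies to any $B\subset A^\theta$. Indeed, $P(B\mid X_S)$ is at most $p_S$, and it vanishes when $p_S>\theta2^{|S|}$.

### 4.2. A comparison inequality

The next lemma is an analogue, for real variables, of the directed noise argument used by Keevash et al. (2024).

**Lemma 4.2.1.** *Let $A$ be increasing, let $1<\lambda\le2$, and put $\rho=1-(\lambda-1)/2$. For any event $B\subset A$,*
$$P(B)^2\le P_\lambda(A)\,\Lambda_\rho(B).$$

**Proof.** Let $X'$ be an independent copy of $X$. Mark each index independently with probability $\lambda-1$. Put $Y_i=\max(X_i,X_i')$ if $i$ is marked and $Y_i=X_i$ otherwise. By concavity of $x^{\lambda-1}$, the distribution function of $Y_i$ satisfies
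$$F_i\bigl(1-(\lambda-1)\overline F_i\bigr)\ge F_i^\lambda .$$
Hence $P(Y\in A)\le P_\lambda(A)$.

Construct $U$ from $X$ by replacing $X_i$ with $X_i'$, with probability $1/2$, at each marked index. Construct $V$ in the same way, with independent choices. Then $(U,V)$ has the law of $(X,X^\rho)$.

Let $\pi$ be the probability that $U\in B$ given $X$, $X'$ and the marks. Then $E\pi=P(B)$ and $E\pi^2=\Lambda_\rho(B)$. Since $U\le Y$ coordinatewise, $\pi$ vanishes unless $Y\in A$. The Cauchy–Schwarz inequality concludes the proof. ∎

## 5. Proof of the results of section 2

### 5.1. Proof of Theorem 2.1.1

Clearly (ii) implies (iii).

*(iii) implies (i).* For $s>0$, let $B=A_t^\theta\cap\{T_\rho1_{A'_t}>s\}$. By (3.1.1) and Lemma 4.1.2,
$$s^2P(B)^2\le\theta^{(1-\rho)/5}P(B)P(A'_t).$$
Consequently,
$$P(A_t^\theta\mid A_t)\le P(T_\rho1_{A'_t}\le s\mid A_t)+\frac{\theta^{(1-\rho)/5}}{s^2}\,\frac{P(A'_t)}{P(A_t)} .$$
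Choosing first $s$ and then $\theta$ makes this ultimately less than any given $\epsilon$. By (2.2.1), the principle holds.

*(i) implies (ii).* For every $n\ge1$, choose $k_n$ and $d_n$ such that the event
$$G_{n,t}=A_t\cap\{\,p_J\ge d_n\text{ for some }J\text{ with }|J|\le k_n\,\}$$
has conditional probability at least $1-1/n$ for large $t$. We may assume that $d_n$ is nonincreasing and that $d_n\le2^{-k_n-1}/n$.

On $G_{n,t}$, let $J^0_{n,t}$ be a set of least cardinality with $p_J\ge d_n$. Ties are broken by a fixed enumeration of the finite sets. Apply Lemma 3.2.2 with $L=n2^{k_n}$. It provides a finite set $\Delta_n\subset(0,d_n]$, not depending on $t$, and $\delta_{n,t}$ in $\Delta_n$ such that, for large $t$,
$$P\bigl(G_{n,t},\ J^0_{n,t}\text{ contains a }\delta_{n,t}\text{-cause}\mid A_t\bigr)\ge1-2/n .\tag{5.1.1}$$

Let $B=A_t\cap\{T_\rho1_{A_t}\le s\}$. Fix $J$ with $|J|\le k_n$, and let $T'$ be $T_\rho$ acting outside $J$. The variables in $J$ are all kept with probability at least $\rho^{k_n}$, so $T'1_B\le s\rho^{-k_n}$ on $B$. The first inequality in (3.1.1), for fixed $X_J$, gives
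$$P(B\mid X_J)^2\le E(1_BT'1_B\mid X_J)\le s\rho^{-k_n}P(B\mid X_J).$$
Thus $P(B\mid X_J)\le s\rho^{-k_n}$. We sum over the causes of cardinality at most $k_n$, and use (5.1.1) and Lemma 3.2.1(i), to obtain
$$P(B\mid A_t)\le\frac2n+\frac{4s\rho^{-k_n}}{(\min\Delta_n)^2}$$
for large $t$. Let $s$ tend to $0$, and then $n$ to infinity. ∎

### 5.2. Proof of Theorem 2.1.2

Keep the notation of the previous proof. Let $n(t)$ tend to infinity so slowly that, ultimately, (5.1.1) holds with $n=n(t)$ and $\min\Delta_{n(t)}\ge\eta_t$. Put $\delta_t=\delta_{n(t),t}$, which tends to $0$, and let $N$ be the number of $\delta_t$-causes.

By (5.1.1), $P(N\ge1\mid A_t)$ tends to $1$. Lemma 3.2.1(iii) gives (2.1.1). Lemma 3.2.1(ii) shows that $P(N\ge2\mid A_t)$ tends to $0$.

Hence $J_t\subset J^0_{n(t),t}$ with conditional probability tending to $1$. For fixed $n$ and $n(t)\ge n$, we have $d_{n(t)}\le d_n$. Minimality then gives $|J^0_{n(t),t}|\le k_n$ on $G_{n,t}\cap G_{n(t),t}$. This proves tightness, and so (i).

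Assertion (ii) is Lemma 3.2.1(iv).

The two laws in (iii) have densities $1_{A_t}/P(A_t)$ and $N1_{A_t}/r_{\delta_t}(A_t)$ with respect to $P$. They are close in total variation because of (2.1.1) and $E(|N-1|\,;A_t)=o(P(A_t))$.

Finally, for fixed $J$, the sequence obtained by redrawing the variables in $J$ has the law of $X$ and is independent of $X_J$. Therefore
$$P(A_t,\ N=1,\ \widetilde X\in E_t)\le EN\cdot P(X\in E_t)\le4P(A_t)P(X\in E_t)/\delta_t^2 ,$$
which gives (iv). ∎

### 5.3. Proof of the results of section 2.2

Apply Lemmas 4.2.1 and 4.1.2 to $B=A^\theta$, with $1-\rho=(\lambda-1)/2$. This gives
$$P(B)^2\le P_\lambda(A)\,\theta^{(\lambda-1)/10}P(B),$$
which is Theorem 2.2.1. In Corollary 2.2.2 we may assume that $\lambda\le2$. The corollary then follows from that theorem, (2.2.1) and Theorem 2.1.2.

We turn to Proposition 2.2.3 and write $\delta=\delta_t$. The function $p_J$ is increasing in $X_j$, so
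$$p_{J\setminus\{j\}}\ge\bigl(1-F_j(X_j-)\bigr)p_J .$$
If $J$ is a cause, it follows that $1-F_j(X_j-)\le\delta^4$ for all $j$ in $J$.

Let $N_k$ count the causes of cardinality $k$, always defined with respect to $P$. We have
$$1_{A_t}\ge N_k1_{A_t}-N_k(N_k-1).$$
The density of $F_j^\lambda$ with respect to $F_j$ at $x$ lies between $\lambda F_j(x-)^{\lambda-1}$ and $\lambda$. The upper bound and Lemma 3.2.1(ii) yield
$$E_\lambda N_k(N_k-1)\le16\lambda^{2k}\delta P(A_t).$$
By monotonicity, $P_\lambda(A_t\mid X_J)\ge p_J$. The lower bound on the density therefore gives
$$E_\lambda(N_k1_{A_t})\ge\lambda^k(1-\delta^4)^{k(\lambda-1)}E(N_k1_{A_t}).$$
Since $E(N_k1_{A_t})\ge P(A_t,\,|J_t|=k)$ and $\delta$ tends to $0$, the proposition follows. ∎

### 5.4. Proof of Theorem 2.3.1

Since $r$ tends to $0$, $\inf_ja_j$ tends to infinity. We may assume that $\lambda\le2$.

*Upper bound.* Fix $\epsilon$, take $c$ from (V2), and put $\theta=r^c$. By Theorem 2.2.1 and (V1),
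$$P(A_t^\theta)\le r^{1+c(\lambda-1)/10-o(1)}=o(r).$$
On $A_t\setminus A_t^\theta$ there is a set $J$ satisfying (2.2.1). By (V2), either $X_j>(1-\epsilon)a_j$ for some $j$, or $X_j>r^ba_j$ for two indices $j$. The first event has probability at most $((1-\epsilon)^{-\alpha}+o(1))\,r$.

For the second event, choose $\alpha'>\alpha$ with $b\alpha'<1/2$. Potter's bounds (Bingham, Goldie and Teugels, 1989, Theorem 1.5.6) give
$$\overline F(a/y)\le Cy^{\alpha'}\overline F(a)$$
for all $y\ge1$ and all large $a$. When $a/y$ is bounded, this follows from the case of a fixed large value of $a/y$ and from $\overline F\le1$. So the second event has probability at most $(Cr^{1-b\alpha'})^2=o(r)$. Let $\epsilon$ tend to $0$.

*Lower bound.* Let $C_j=\{X_j>(1+\epsilon)a_j\}$. By Bonferroni's inequality, monotonicity and (V3),
$$P(A_t)\ge\sum_jP(C_j)\,P\bigl(A_t\mid X_j=(1+\epsilon)a_j\bigr)-r^2\ge\bigl((1+\epsilon)^{-\alpha}-o(1)\bigr)r .$$
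Let $\epsilon$ tend to $0$ again. ∎

### 5.5. Proof of Theorems 2.4.1 and 2.4.2

Let $x_0>0$ be a lower bound for the $X_i$, and let $0<\alpha'<\alpha$. By Potter's bounds there is $C\ge1$ such that
$$\overline F(cy)\le Cc^{-\alpha'}\overline F(y)\qquad\text{for }c\ge1,\ y\ge x_0 .$$
Put $c_\lambda=(C\lambda)^{1/\alpha'}$. For $y\ge x_0$,
$$1-F(c_\lambda y)^\lambda\le\lambda\overline F(c_\lambda y)\le\overline F(y).$$
For $y<x_0$, the two ends of this inequality compare in the same way because $\overline F(y)=1$. So a variable with distribution function $F^\lambda$ is stochastically smaller than $c_\lambda X_1$. The assumptions on $M$ then give
$$P_\lambda(M>t)\le P(M>t/c_\lambda).\tag{5.5.1}$$

Under the hypothesis of Theorem 2.4.1, this shows that
$$\limsup\frac{P_\lambda(M>t)}{P(M>t)}\le(C\lambda)^{\beta/\alpha'}.$$
Corollary 2.2.2 gives the principle. For $k>\beta/\alpha$, choose $\alpha'$ with $k>\beta/\alpha'$ and let $\lambda$ tend to infinity in Proposition 2.2.3. We find that $P(|J_t|=k\mid M>t)$ tends to $0$. Since $|J_t|$ is tight, Theorem 2.4.1 is proved.

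For Theorem 2.4.2, the lower bound follows from $M\ge M_k$. Let $-\beta$ be the index of $h$, put $c=c_2$, and fix $\epsilon$ in $(0,1)$. Take $\theta$ so small that $\theta^{1/10}c^\beta<1$, and take a large $k\ge\log_2(1/\theta)$.

By the weak law, for large $t$ any set satisfying (2.2.1) has $M(X1_J)>(1-\epsilon)t$. Theorem 2.2.1 with $\lambda=2$ and (5.5.1) therefore give
$$P(M>t)\le P\bigl(M_k>(1-\epsilon)t\bigr)+\theta^{1/10}P(M>t/c).$$
This is an inequality of the type introduced by Hoffmann-Jørgensen (1974) for sums. For $u(t)=P(M>t)/h(t)$, it yields
$$u(t)\le(1-\epsilon)^{-\beta}+o(1)+\bigl(\theta^{1/10}c^\beta+o(1)\bigr)u(t/c).$$
The function $u$ is locally bounded on some half-line. Induction over the intervals $[c^nt_0,c^{n+1}t_0]$, with $t_0$ large, shows that it is ultimately bounded. Consequently,
$$\limsup u(t)\le\frac{(1-\epsilon)^{-\beta}}{1-\theta^{1/10}c^\beta} .$$
Letting $\theta$ and $\epsilon$ tend to $0$ completes the proof. ∎
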